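\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{corollary*}{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\law}{\operatorname{law}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}

\title{Partial associativity in NIP structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a cancellative binary operation of bounded VC-dimension, for instance one definable in an NIP structure, which is associative on a positive proportion of the triples from a finite set agrees with a group operation on a positive proportion of the pairs. The group can be taken finite-by-nilpotent. For arbitrary operations Gowers and Long obtain only an approximation in a metric group, and Green showed that exact agreement can fail. The main step is a group configuration theorem for finite sets that tolerates a fixed proportion of errors, independent of the doubling constant. It also gives a Breuillard--Green--Tao type theorem for sets of small doubling in cancellative semigroups.
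\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A group can often be recovered from a few identities that hold generically. The classical results of this kind are Weil's group chunk theorem, the Acz\'el--Belousov--Hossz\'u theorem on quasigroups \cite{ABH}, and Hrushovski's group configuration theorem for stable theories (see \cite{Pi}). Elekes and Szab\'o \cite{ES} brought the last of these to bear on finite sets, and their theorem now has higher-dimensional, stable and $o$-minimal versions \cite{BB,CPS}. In this line of work a dimension or a topology is what turns an identity that holds often into one that holds generically. Outside stability there are also reconstruction theorems for generically stable types \cite{Wa}, definable partial types \cite{HR} and definable measures \cite{Ch}. These assume from the outset that the identities hold generically.

Gowers and Long \cite{GL} studied the problem with no ambient geometry. By a \emph{table} we mean a partial function $f\colon X\times Y\to Z$ which is injective in each variable, that is, a partial Latin square. The elements of $X,Y,Z$ are its \emph{rows}, \emph{columns} and \emph{symbols}, and we often write $xy$ for $f(x,y)$. A \emph{cuboctahedron} is a repeated $2\times2$ array: it consists of rows $x_1,x_2,x_1',x_2'$ and columns $y_1,y_2,y_1',y_2'$ with $x_iy_j=x_i'y_j'$ for all $i,j$. An $n\times n$ table has at most $n^5$ cuboctahedra, group tables attain this bound, and $\varepsilon n^3$ associative triples give rise to $\varepsilon^4n^5$ cuboctahedra.

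The basic question is whether a table with $\varepsilon n^5$ cuboctahedra has a dense part in common with a group table. Gowers and Long prove that a dense part is approximated by multiplication in a metric group. They conjectured that the exact statement fails for the operation obtained by rounding to a net in $\mathrm{SO}(3)$, and Green \cite{Gr} confirmed this. Exact statements are available for operations on a finite set which are associative on nearly all triples (see \cite{EKKRV}, and the work of Levi described in \cite{GL}). There remains the problem of deciding which tables with a small positive density of cuboctahedra do come from groups.

We give a positive answer for all tables of bounded VC-dimension (Definition \ref{def:vc}). These include every table definable in an NIP structure, and we make no assumption of rank, distality or general position. Let $\cN_r$ be the class of groups having a finite normal subgroup whose quotient is $r$-generated and nilpotent of class at most $r$.

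\begin{definition}
A table is \emph{$(\eta,r)$-group-like} on a finite rectangle $A\times B$ if there are a group $G\in\cN_r$, injections $\varphi\colon A\to G$ and $\psi\colon B\to G$, and a partial injection $\omega$ from the symbols to $G$, such that
\[
\omega(xy)=\varphi(x)\psi(y)
\]
for all but at most $\eta|A||B|$ pairs $(x,y)\in A\times B$. Here and below, an equation with an undefined term counts as false.
\end{definition}

\begin{theorem*}[Theorem \ref{thm:nip}]
For all $d\in\mathbb N$ and $\varepsilon,\eta>0$ there is $r$ with the following property. In a table of VC-dimension at most $d$, let $A,B,C$ be sets of at most $n$ rows, columns and symbols which span at least $\varepsilon n^5$ cuboctahedra. Then there are $A'\subseteq A$ and $B'\subseteq B$ of size at least $n/r$ such that the table is $(\eta,r)$-group-like on $A'\times B'$, and $xy\in C$ for a proportion at least $\varepsilon/5$ of the pairs in $A'\times B'$.
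\end{theorem*}

The statement about associative triples in the abstract follows (Corollary \ref{cor:assoc}). The VC-dimension is used only to verify the hypothesis of the next criterion, which holds for all tables.

\begin{corollary*}[Corollary \ref{cor:corner}]
For all $K\geq1$ and $\eta>0$ there is $r$ with the following property. Let $A\times B\to C$ be a finite table with $|A|,|B|\geq n$ and $|C|\leq Kn$. Assume that for some partial function $\Phi\colon C^3\to C$ we have
\[
x_2y_2=\Phi(x_1y_1,\,x_1y_2,\,x_2y_1)
\]
for a proportion at least $1-\eta$ of the quadruples in $A^2\times B^2$. Then the table is $(10^9\eta,r)$-group-like on a subrectangle with sides of size at least $n/r$.
\end{corollary*}

Conversely, on a group-like rectangle the fourth corner is predictable from the other three (Remark \ref{rem:converse}). The essential feature of the criterion is that the permitted error does not depend on $K$. In an NIP structure we can make $\eta$ small by passing to a subrectangle, but doing so may make $K$ much larger than $1/\eta$.

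A second application involves no tameness assumption. Cancellative semigroups need not embed in groups \cite{Ma}, so the structure theorem for approximate groups \cite{BGT} does not apply to them directly.

\begin{theorem*}[Theorem \ref{thm:semigroup}]
For all $K\geq1$ and $\eta>0$ there is $r$ with the following property. If $A$ is a non-empty finite subset of a cancellative semigroup and $|AA|\leq K|A|$, then multiplication is $(\eta,r)$-group-like on $A'\times B'$ for some $A',B'\subseteq A$ of size at least $|A|/r$.
\end{theorem*}

All of these results come from a group configuration theorem for finite tables, Theorem \ref{thm:config}, which is proved as follows. First we choose a dense set of rows that nearly minimizes the entropy of a random entry. The distribution of that entry is then almost invariant under the maps carrying one row to another. This step plays the role of the almost-periodicity lemmas of Sanders \cite{Sa} and Croot--Sisask \cite{CrS}, but needs no group. Next we identify maps that agree almost everywhere for this distribution, as is done for an exactly invariant measure in the group chunk theorem of \cite{Ch}. Errors do not accumulate, because two approximate symmetries of a table agree either nearly everywhere or nearly nowhere. Kun and Thom \cite{KT} use a similar dichotomy for approximate automorphisms of expanders. The quotient is a finite local group, to which the theorem of Breuillard, Green and Tao applies. Our bounds are ineffective.

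Section \ref{sec:prelim} collects what we need about Loeb measures and local groups. Section \ref{sec:config} contains the group configuration theorem and the criterion above, and Section \ref{sec:nip} treats tables of bounded VC-dimension. In Section \ref{sec:further} we consider definable relations with bounded fibres and cancellative semigroups.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Random variables take finitely many values. We write $H$ for entropy, $I$ for mutual information, and $\|\lambda-\lambda'\|=\max_E|\lambda(E)-\lambda'(E)|$ for the distance between two distributions. By Pinsker's inequality, $\law(U,V)$ is within $\sqrt{I(U;V)/2}$ of $\law(U)\otimes\law(V)$.

The two main proofs take place in an ultraproduct of counterexamples, in which the parameter $n$ is infinite. There, sets, maps, words and random variables are internal unless we say otherwise. We write $O(1)$ for a quantity bounded by a standard real, and $\st$ for the standard part. A hyperfinite set $X$ is \emph{large} if $n=O(|X|)$.

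\subsection{Loeb measures and VC-dimension}
A product $X_1\times\dots\times X_k$ of hyperfinite sets carries the Loeb probability measure $\mu$, and these measures satisfy Fubini's theorem (see \cite{ESz}). A \emph{box} is a product of internal subsets of the $X_i$. A measurable set or function is \emph{rectangular} if it agrees almost everywhere with one that is measurable for the $\sigma$-algebra generated by the boxes. A rectangular set is a limit in measure of finite disjoint unions of boxes. So if it has positive measure, then it has density arbitrarily close to $1$ in some box of positive measure.

\begin{lemma}\label{lem:gram}
If $a(x,t)$ and $b(y,t)$ are bounded measurable functions, then $\int a(x,t)b(y,t)\,d\mu(t)$ is a rectangular function of $(x,y)$.
\end{lemma}
\begin{proof}
For independent random $t_1,\dots,t_k$, the function $\frac1k\sum_i a(x,t_i)b(y,t_i)$ is rectangular. Its expected squared $L^2$-distance from the integral is $O(1/k)$.
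\end{proof}

We say that $E\subseteq X_1\times\dots\times X_k$ has \emph{VC-dimension at most $d$} if for each $i$ the subsets of $X_i$ obtained by fixing the other coordinates form a family of VC-dimension at most $d$. The following is the qualitative form of the regularity lemma for such relations.

\begin{fact}[\cite{FPS}; see also \cite{CS}]\label{fact:vc}
An internal subset of a product of hyperfinite sets is rectangular if its VC-dimension is a standard integer.
\end{fact}

\subsection{Finite local groups}
We follow \cite[Appendix B]{BGT}. A \emph{local group} is a set with an identity, an inversion and a partial multiplication. Products with the identity, and of an element with its inverse, are defined and have the usual values. We require that $(gh)k=g(hk)$ and $(gh)^{-1}=h^{-1}g^{-1}$ whenever both sides are defined, and that both cancellation laws hold. A longer product is \emph{well defined} if all ways of bracketing it exist and agree.

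The next fact says that an ultraproduct of approximate groups contains a large nondegenerate coset nilprogression in normal form. We spell out the properties that we use.

\begin{fact}[{\cite[Theorems 2.10 and 4.2]{BGT}}]\label{fact:bgt}
Let $L$ be an ultraproduct of finite local groups. Let $T\subseteq L$ be symmetric and contain $1$, with $T^{200}$ well defined and $T^2\subseteq XT$ for a symmetric set $X\subseteq T^3$ of size $O(1)$. Then there are standard $r,M$, a subgroup $H\subseteq L$, elements $u_1,\dots,u_r$ normalizing $H$, and infinite $N_1,\dots,N_r$ with the following properties. Give weight $1/N_i$ to the letters $u_i^{\pm1}$ and weight $0$ to the letters from $H$, and let the weight of a word be the sum of the weights of its letters.
\begin{enumerate}
\item Every word of weight at most $1$ has a well-defined value, lying in $T^4$.
\item For $i<j$, each of the two elements $u_i^{\mp1}u_ju_i^{\pm1}$ is the value of $u_jw$ for some word $w$ in $H,u_{j+1},\dots,u_r$ of weight at most $M/(N_iN_j)$.
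\item The elements $u_1^{k_1}\cdots u_r^{k_r}h$ with $|k_i|\leq N_i/M$ and $h\in H$ are distinct.
\item $|T|\leq M|H|N_1\cdots N_r$.
\end{enumerate}
\end{fact}

Breuillard, Green and Tao also show how to pass from a local approximate group to a global one. We derive the precise form that we need.

\begin{lemma}\label{lem:global}
In the setting of Fact \ref{fact:bgt} there are a set $P\ni1$ with $P^2\subseteq T^4$ and $|T|=O(|P|)$, an ultraproduct $G$ of groups in $\cN_r$, and an injection $\iota\colon P^2\to G$ such that $\iota(pq)=\iota(p)\iota(q)$ for all $p,q\in P$.
\end{lemma}
\begin{proof}
By downward induction we build internal groups $G_{r+1}=H$ and $G_i=\langle u_i\rangle\ltimes G_{i+1}$, with $\langle u_i\rangle$ internally infinite cyclic. We maintain the following property, for some standard $\rho_i>0$.
\begin{itemize}
\item[$(*)_i$] For each word in $H,u_i,\dots,u_r$ of weight $\lambda\leq\rho_i$ there is a word $u_i^{k_i}\cdots u_r^{k_r}h$ of weight $O(\lambda)$ which is equal to it both in $L$ and in $G_i$.
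\end{itemize}
After decreasing $\rho_i$, it follows from $(*)_i$ and (3) that two such words of weight at most $\rho_i$ are equal in $L$ if and only if they are equal in $G_i$.

Suppose that $G_{i+1}$ has been built. By (2), conjugation in $L$ by $u_i$ or by $u_i^{-1}$ is given by a substitution of words for the generators of $G_{i+1}$, and this substitution multiplies weights by at most $1+M/N_i$. The defining relators of $G_{i+1}$ are the multiplication table of $H$ and the conjugation relations. They have infinitesimal weight and are trivial in $L$. The same is true of their images under the substitutions, so these images are trivial in $G_{i+1}$. Thus both substitutions define endomorphisms of $G_{i+1}$. For the same reason they are mutually inverse. This defines $G_i$.

Take a word in $H,u_i,\dots,u_r$ of weight $\lambda\leq1$. It has at most $\lambda N_i$ letters $u_i^{\pm1}$. Move them to the left one at a time, using the substitutions. The weight never exceeds $(1+M/N_i)^{\lambda N_i}\lambda\leq e^M\lambda$, so for small $\lambda$ every step is valid in $L$ by (1). Now $(*)_{i+1}$ gives $(*)_i$.

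Let $G=G_1$. By (2) the groups $G_i/H$ form a central series of $G/H$. Let $P$ be the set of values in $L$ of the words of weight at most $\rho_1/2$, and let $\iota$ send the value in $L$ of a word of weight at most $\rho_1$ to its value in $G$. The bound on $|T|$ follows from (3) and (4).
\end{proof}

\section{A group configuration theorem for finite tables}\label{sec:config}

\begin{theorem}\label{thm:config}
For all $K\geq1$ and $\eta>0$ there is $r$ with the following property. Let $f_1\colon A\times B_1\to C_1$, $f_2\colon A\times B_2\to C_2$ and $F\colon C_1\times C_2\to D$ be tables on non-empty finite sets, and let $\kappa\colon B_1\times B_2\to D$ be a partial function. Assume that for some real $n>0$ we have $|A|,|B_1|\geq n$, $|C_1|\leq Kn$ and $|C_2|\leq K|B_2|$, and that
\begin{equation}\label{eq:config}
F\bigl(f_1(x,y_1),f_2(x,y_2)\bigr)=\kappa(y_1,y_2)
\end{equation}
for a proportion at least $1-\eta$ of the triples in $A\times B_1\times B_2$. Then $f_1$ is $(10^8\eta,r)$-group-like on $A'\times B'$ for some $A'\subseteq A$ and $B'\subseteq B_1$ of size at least $n/r$.
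\end{theorem}

The proof occupies Sections \ref{sec:measure}--\ref{sec:coord}. We may assume that $\eta<10^{-8}$, since otherwise the conclusion is trivial. Suppose that there is a counterexample for every $r$. It has $n>r$, because a single defined entry is group-like. Pass to an ultraproduct. By \L o\'s's theorem, it suffices to find large $A',B'$ on which $f_1$ is internally $(10^8\eta,r)$-group-like for a standard $r$.

At least half of the entries of $f_i$ are defined, so $|A|,|B_i|\leq2|C_i|$. Fill its empty cells from a Latin rectangle on $\max(|A|,|B_i|)$ new symbols, on which $F$ is undefined. Now $f_1$ and $f_2$ are total, $|C_i|=O(|B_i|)$ and $|C_1|=O(n)$. We write $xy$ for $f_i(x,y)$ when $y\in B_i$. After discarding at most half of $A$, we may assume that
\begin{equation}\label{eq:rows}
\text{for each $x\in A$, \eqref{eq:config} fails for at most $2\eta|B_1||B_2|$ pairs $(y_1,y_2)$.}
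\end{equation}
We give $F$ the value $\bot$ where it is undefined, and write $a\doteq b$ for $a=b\neq\bot$.

\subsection{An almost invariant measure}\label{sec:measure}

\begin{lemma}\label{lem:entropy}
There is a large set $A_0\subseteq A$ with the following property. Let $x,y_1,y_2$ be uniform in $A_0,B_1,B_2$. Let $W$ be any random variable such that $I(x;W)=O(1)$ and $(x,W)$, $y_1$, $y_2$ are independent. Then, with $\nu_i=\law(xy_i)$,
\[
\|\law(W,xy_1,xy_2)-\law(W)\otimes\nu_1\otimes\nu_2\|\leq\eta.
\]
\end{lemma}
\begin{proof}
For a distribution $\lambda$ on $A$ put
\[
h(\lambda)=\sum_{i=1}^2\bigl(H(xy_i)-\log|B_i|\bigr),
\]
where $x$ has law $\lambda$ and is independent of the uniform $y_i$. The function $h$ is concave, and $0\leq h(\lambda)\leq\sum_i\log(|C_i|/|B_i|)=O(1)$. Write $h(X)$ when $\lambda$ is uniform on $X$. Let $h_0$ be the infimum of $\st h(X)$ over all large $X\subseteq A$, and choose a large $A_0$ with $\st h(A_0)<h_0+\eta^2/2$.

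Given $W$, let $\lambda_W$ be the conditional law of $x$. We claim that $\st\E\,h(\lambda_W)\geq h_0$. The random variable $j=\log(|A_0|\lambda_W(x))$ satisfies $\E j=I(x;W)$ and $\E e^{-j}\leq1$. Hence $\E\max(j,0)\leq I(x;W)+1\leq J$ for a standard $J$, and $\Pr(j>t)\leq J/t$ for every standard $t>0$.

Refine $W$ to $W'=(W,1_{j\leq t})$. Call a value $(w,1)$ of $W'$ \emph{flat} if $\Pr(j\leq t\mid W=w)\geq1/2$. All the other values of $W'$ together have probability at most $2J/t$. At a flat value, every atom of $\lambda_{W'}$ has mass at most $2e^t/|A_0|$. So $\lambda_{W'}$ is a convex combination of uniform distributions on sets of size $\lfloor|A_0|/2e^t\rfloor$, and such sets are large. Concavity gives
\[
\st\E\,h(\lambda_W)\geq\st\E\,h(\lambda_{W'})\geq(1-2J/t)h_0,
\]
and the claim follows as $t\to\infty$. Consequently
\[
I(xy_1;W)+I(xy_2;W)=h(A_0)-\E\,h(\lambda_W)\leq\eta^2/2.
\]
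The claim also applies to $(W,xy_1)$ in place of $W$, since
\[
I(x;W,xy_1)\leq I(x;W)+\log(|C_1|/|B_1|)=O(1).
\]
Thus $I(xy_2;W,xy_1)\leq\eta^2/2$ as well. Two applications of Pinsker's inequality finish the proof.
\end{proof}

Fix $A_0,\nu_1,\nu_2$ as in the lemma. Let $m$ be the law of $(z_1,z_2,F(z_1,z_2))$, where $(z_1,z_2)$ has law $\nu_1\otimes\nu_2$. The group $\Sigma=\Sym(C_1)\times\Sym(C_2)$ acts on such triples through the first two coordinates. For $g=(g_1,g_2)\in\Sigma$ define
\[
|g|=\|g_*m-m\|.
\]
Then $|gh|\leq|g|+|h|$, $|g^{-1}|=|g|$ and $\|(g_i)_*\nu_i-\nu_i\|\leq|g|$. For $z,z'\in C_1$, the quantity
\[
e(g;z,z')=\nu_2\{v\in C_2: F(z',g_2v)\doteq F(z,v)\text{ fails}\}
\]
measures how far $g$ is from being a symmetry of $F$ that takes $z$ to $z'$.

By \eqref{eq:rows} and Lemma \ref{lem:entropy} with constant $W$, the set where $F=\bot$ has $\nu_1\otimes\nu_2$-measure at most $3\eta$. Since $m$ is concentrated on the graph of $F$, it follows that
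\begin{equation}\label{eq:mean}
\E_{z\sim\nu_1}\,e(g;z,g_1z)\leq|g|+3\eta.
\end{equation}

\begin{lemma}\label{lem:translations}
Let $x,x'\in A_0$, $y_1,y\in B_1$ and $y_2\in B_2$ be uniform and independent. There is $g\in\Sigma$, depending only on $(x,x',y_1,y_2)$, such that
\[
\E\bigl(|g|+e(g;xy,x'y)\bigr)\leq60\eta.
\]
\end{lemma}
\begin{proof}
Let $W=(xy_1,xy_2,x'y_1,x'y_2)$ if $F(xy_1,xy_2)\doteq F(x'y_1,x'y_2)$, and let $W=\bot$ otherwise. As $F$ is a table, $W$ is determined by one bit together with the triple $(xy_1,xy_2,x'y_1)$. Given $x$, this triple is uniform on a set of size $|B_1||B_2||A_0|$. Therefore
\[
I(x;W)\leq\log\frac{2|C_1|^2|C_2|}{|B_1||B_2||A_0|}=O(1).
\]
By symmetry $I(x';W)=O(1)$.

If $W=(a_1,a_2,b_1,b_2)$, the equations
\[
F(g_1z,b_2)\doteq F(z,a_2),\qquad F(b_1,g_2v)\doteq F(a_1,v)
\]
define partial injections $g_1$ of $C_1$ and $g_2$ of $C_2$. Extend them to permutations in a way that depends only on $W$. If $W=\bot$, let $g=1$.

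Take one more independent uniform $y'\in B_2$, and put
\[
\zeta=(xy,xy',F(xy,xy')),\qquad \zeta'=(x'y,x'y',F(x'y,x'y')).
\]
With probability at least $1-16\eta$, equation \eqref{eq:config} holds at all eight triples in $\{x,x'\}\times\{y_1,y\}\times\{y_2,y'\}$. In that case $W\neq\bot$ and $g\zeta=\zeta'$. By Lemma \ref{lem:entropy}, the laws of $(W,\zeta)$ and $(W,\zeta')$ are both within $\eta$ of $\law(W)\otimes m$. As $g$ is a function of $W$, we obtain $\E|g|\leq18\eta$.

Similarly, $x'y=g_1(xy)$ with probability at least $1-16\eta$, and $\law(W,xy)$ is within $\eta$ of $\law(W)\otimes\nu_1$. So \eqref{eq:mean} gives
\[
\E\,e(g;xy,x'y)\leq16\eta+\eta+\E|g|+3\eta\leq38\eta.\qedhere
\]
\end{proof}

\subsection{The local group of approximate symmetries}\label{sec:local}
Define $d(g,h)=\nu_2\{v:g_2v\neq h_2v\}$. This is a left-invariant pseudometric on $\Sigma$, and
\begin{equation}\label{eq:right}
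d(gk,hk)\leq d(g,h)+|k|,\qquad d(g^{-1},h^{-1})\leq d(g,h)+|h|.
\end{equation}

\begin{lemma}\label{lem:gap}
Let $g,h\in\Sigma$ and $z,z',z''\in C_1$.
\begin{enumerate}
\item $e(gh;z,z'')\leq e(h;z,z')+e(g;z',z'')+|h|$.
\item $d(g,h)\leq e(g;z,z')+e(h;z,z')$.
\item If $e(g;z,z')+e(h;z,z'')+d(g,h)<1$, then $z'=z''$.
\item Let $\delta=|g|+|h|+3\eta$. Then $d(g,h)\leq\delta$ or $d(g,h)\geq1-\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For $v$ with law $\nu_2$, the equation $F(z',h_2v)\doteq F(z,v)$ fails with probability $e(h;z,z')$. The equation $F(z'',g_2h_2v)\doteq F(z',h_2v)$ fails with probability at most $e(g;z',z'')+|h|$.

(2) If $F(z',g_2v)\doteq F(z,v)\doteq F(z',h_2v)$, then $g_2v=h_2v$.

(3) For some $v$ we have $g_2v=h_2v$ and $F(z',g_2v)\doteq F(z,v)\doteq F(z'',h_2v)$. Hence $z'=z''$.

(4) Let $k=h^{-1}g$ and suppose that $d(k,1)<1-\delta$. By \eqref{eq:mean} there is $z$ with $e(k;z,k_1z)\leq\delta$. Then $F(k_1z,k_2v)\doteq F(z,v)$ holds for some $v$ fixed by $k_2$, so $k_1z=z$. Now every $v$ for which this equation holds is fixed by $k_2$. Hence $d(k,1)\leq\delta$.
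\end{proof}

Put $\tau=10^{-2}$ and $\Lambda=\{g\in\Sigma:|g|\leq\tau\}$. For $g,h\in\Lambda$ write $g\sim h$ if $d(g,h)\leq1/2$. By Lemma \ref{lem:gap}(4) this implies $d(g,h)\leq3\tau$, so $\sim$ is an equivalence relation. Let $L=\Lambda/{\sim}$. For $g,h,k\in\Lambda$ declare that $[g]^{-1}=[g^{-1}]$, and that $[g][h]=[k]$ if $d(gh,k)\leq1/2$.

\begin{lemma}\label{lem:local}
$L$ is a local group, and $|L|\leq2|C_1|$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:gap}(4), the condition $d(gh,k)\leq1/2$ implies $d(gh,k)\leq4\tau$. By \eqref{eq:right}, changing the three representatives increases this distance by at most $10\tau$, so the condition depends only on the classes. Two possible values of $k$ are within $8\tau$ of each other, hence equivalent. Inversion is well defined by \eqref{eq:right}, and the laws for the identity and for inverses are clear.

If $([g][h])[k]$ and $[g]([h][k])$ are both defined, their representatives are within $9\tau$ of $ghk$, so they are equivalent. If $[g][h]=[g'][h]$ or $[h][g]=[h][g']$, then $d(g,g')\leq9\tau$, so $g\sim g'$. If $[g][h]=[k]$, then $d(h^{-1}g^{-1},k^{-1})\leq5\tau$. Thus $L$ is a local group.

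For each class choose a representative $g$, and let
\[
Z_g=\{z\in C_1:e(g;z,g_1z)\leq4\tau\}.
\]
Then $\nu_1(Z_g)\geq1/2$ by \eqref{eq:mean}. If $z\in Z_g\cap Z_h$ and $g_1z=h_1z$, then $g\sim h$ by Lemma \ref{lem:gap}(2). So each $z$ lies in at most $|C_1|$ of the sets $Z_g$, and $|L|/2\leq|C_1|$.
\end{proof}

Put $\sigma=10^{-5}$ and $S=\{[g]:|g|\leq\sigma\}$. The set $S$ is symmetric and contains $1$. Since $|\cdot|$ is subadditive, products of at most $1000$ elements of $S$ are well defined and are computed by multiplying representatives in $\Sigma$.

In the notation of Lemma \ref{lem:translations}, call a value $(x_0,y_1,y_2)$ of $(x,y_1,y_2)$ \emph{good} if the conditional expectation of $|g|+e(g;x_0y,x'y)$ is at most $120\eta$. At least half of the values are good. Once a good value is fixed, $g=g(x')$ depends only on $x'$. The set $A_1$ of all $x'\in A_0$ with
\begin{equation}\label{eq:goodrow}
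|g(x')|+\E_{y\in B_1}\,e(g(x');x_0y,x'y)\leq240\eta
\end{equation}
then contains at least half of $A_0$.

\begin{lemma}\label{lem:inject}
For a good value, $x'\mapsto[g(x')]$ is an injection from $A_1$ to $S$. In particular $S$ is large.
\end{lemma}
\begin{proof}
The map takes values in $S$ because $240\eta\leq\sigma$. Suppose that $g(x')\sim g(x'')$. By \eqref{eq:goodrow} there is $y$ with
\[
e(g(x');x_0y,x'y)+e(g(x'');x_0y,x''y)\leq480\eta.
\]
Lemma \ref{lem:gap}(3) gives $x'y=x''y$, so $x'=x''$.
\end{proof}

Choose a maximal $X\subseteq S^4$ for which the sets $aS$, $a\in X$, are disjoint. Then $|X|\leq|L|/|S|=O(1)$ and $S^4\subseteq XS^2$. Hence Fact \ref{fact:bgt} applies to $T=S^2$, with the set $X\cup X^{-1}$. Fix $P$, $G$ and $\iota$ given by Lemma \ref{lem:global}. Then $P$ is large and $P\subseteq P^2\subseteq S^8$. For each $p\in P$ fix a representative $\tilde p$ with $|\tilde p|\leq8\sigma$.

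\subsection{Coordinates on a large rectangle}\label{sec:coord}

\begin{proof}[Proof of Theorem \ref{thm:config}]
For $z\in C_1$ put $\theta(z)=\E_{p\in P}\,e(\tilde p;\tilde p_1^{-1}z,z)$. Since $\tilde p_1$ moves $\nu_1$ by at most $8\sigma$, inequality \eqref{eq:mean} gives
\[
\E_{x\in A_0}\E_{y\in B_1}\theta(xy)=\E_{z\sim\nu_1}\theta(z)\leq16\sigma+3\eta\leq17\sigma.
\]
So $\E_y\theta(xy)>68\sigma$ for at most a quarter of the rows $x\in A_0$. We may therefore fix a good value $(x_0,y_1,y_2)$ such that
\begin{equation}\label{eq:theta}
\E_{y\in B_1}\theta(x_0y)\leq68\sigma.
\end{equation}
Let $A_1$ and $g(x')$ be the corresponding objects.

\emph{Rows.} The map $(x',p)\mapsto[g(x')]p^{-1}$ from $A_1\times P$ to $S^9$ takes some value $t$ at least $|A_1||P|/|L|$ times. Hence
\[
A'=\{x'\in A_1:[g(x')]\in tP\}
\]
is large. By Lemma \ref{lem:inject}, the formula $\alpha(x')=t^{-1}[g(x')]$ defines an injection $A'\to P$.

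\emph{Columns.} By \eqref{eq:goodrow}, the set $B^*$ of all $y\in B_1$ with
\begin{equation}\label{eq:goodcolumn}
\E_{x'\in A'}\,e(g(x');x_0y,x'y)\leq480\eta
\end{equation}
contains at least half of $B_1$. By \eqref{eq:theta} and Markov's inequality, at least a quarter of the pairs $(y,p)\in B_1\times P$ satisfy
\[
y\in B^*\quad\text{and}\quad e\bigl(\tilde p;\tilde p_1^{-1}(x_0y),x_0y\bigr)\leq\tau.
\]
Among these pairs, at least $|B_1||P|/(4|C_1|)$ have the same value $z_0$ of $\tilde p_1^{-1}(x_0y)$. For the pairs with this value, $p$ determines $y$ because $x_0y=\tilde p_1z_0$. Also $y$ determines $p$, by Lemma \ref{lem:gap}(2). We obtain a large set $B'\subseteq B^*$ and an injection $\beta\colon B'\to P$ such that
\begin{equation}\label{eq:column}
e(\tilde p;z_0,x_0y)\leq\tau\quad\text{whenever }y\in B'\text{ and }p=\beta(y).
\end{equation}

\emph{Symbols.} For $z\in C_1$, put $\gamma(z)=[k]$ if $k\in\Lambda$ and $e(k;z_0,z)\leq3\tau$. This is a well-defined partial function by Lemma \ref{lem:gap}(2). It is injective by Lemma \ref{lem:gap}(3).

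By \eqref{eq:goodcolumn}, all but a proportion $480\eta/\tau\leq10^8\eta$ of the pairs $(x',y)\in A'\times B'$ satisfy $e(g(x');x_0y,x'y)\leq\tau$. Consider such a pair, and let $p=\beta(y)$. The symbol $x'y$ is one of the original symbols, since $F(x'y,\cdot)$ is defined somewhere. By \eqref{eq:column} and Lemma \ref{lem:gap}(1),
\[
e\bigl(g(x')\tilde p;z_0,x'y\bigr)\leq2\tau+8\sigma\leq3\tau.
\]
Therefore $\gamma(x'y)=[g(x')]p=t\,\alpha(x')\beta(y)$. Put $\varphi=\iota\circ\alpha$ and $\psi=\iota\circ\beta$, and let $\omega(z)=\iota(t^{-1}\gamma(z))$ whenever $\gamma(z)\in tP^2$. These maps are injective, and $\omega(x'y)=\varphi(x')\psi(y)$ for each of the pairs above.
\end{proof}

\subsection{Predicting the fourth corner}
Call a relation $R\subseteq C^4$ \emph{Latin} if any three coordinates of an element of $R$ determine the fourth.

\begin{corollary}\label{cor:four}
For all $K\geq1$ and $\eta>0$ there is $r$ with the following property. Let $f_{ij}\colon A_i\times B_j\to C$, for $i,j\in\{1,2\}$, be finite tables with $|A_i|,|B_j|\geq n$ and $|C|\leq Kn$. Let $R\subseteq C^4$ be Latin, and assume that
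\[
\bigl(f_{11}(x_1,y_1),f_{12}(x_1,y_2),f_{21}(x_2,y_1),f_{22}(x_2,y_2)\bigr)\in R
\]
for a proportion at least $1-\eta$ of $A_1\times A_2\times B_1\times B_2$. Then $f_{21}$ is $(2\cdot10^8\eta,r)$-group-like on a subrectangle with sides of size at least $n/r$.
\end{corollary}
\begin{proof}
We may assume that $\eta\leq1/4$. For $c\in C$ let $B_c\subseteq B_1$ be the set of columns of $f_{11}$ which contain $c$. The symbols with $|B_c|<n/(4K)$ fill at most a quarter of the cells of $f_{11}$, and at most a quarter of the cells are empty. So there is $c$ with $|B_c|\geq n/(4K)$ such that, conditionally on $f_{11}(x_1,y_1)=c$, the displayed condition fails with probability at most $2\eta$.

Under this conditioning $y_1$ is uniform in $B_c$, and $x_1=x_1(y_1)$ is a function of it. Put $F(z,z')=z''$ if $(c,z'',z,z')\in R$, and $\kappa(y_1,y_2)=f_{12}(x_1(y_1),y_2)$. Then $F$ is a table. Apply Theorem \ref{thm:config} to $f_{21}$ on $A_2\times B_c$ and $f_{22}$, with $n/(4K)$, $4K^2$, $2\eta$ in place of $n$, $K$, $\eta$.
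\end{proof}

\begin{corollary}\label{cor:corner}
For all $K\geq1$ and $\eta>0$ there is $r$ with the following property. Let $A\times B\to C$ be a finite table with $|A|,|B|\geq n$ and $|C|\leq Kn$. Assume that for some partial function $\Phi$ we have $x_2y_2=\Phi(x_1y_1,x_1y_2,x_2y_1)$ for a proportion at least $1-\eta$ of $A^2\times B^2$. Then the table is $(10^9\eta,r)$-group-like on a subrectangle with sides of size at least $n/r$.
\end{corollary}
\begin{proof}
Let $R$ be the set of $2\times2$ arrays of symbols which satisfy $z_{22}=\Phi(z_{11},z_{12},z_{21})$, and continue to do so after interchanging their rows, their columns, or both. Then $R$ is Latin, and a random array $(x_iy_j)$ lies in $R$ with probability at least $1-4\eta$. Apply Corollary \ref{cor:four}.
\end{proof}

\begin{remark}\label{rem:converse}
On an $(\eta,r)$-group-like rectangle the function
\[
\Phi(z_{11},z_{12},z_{21})=\omega^{-1}\bigl(\omega(z_{21})\omega(z_{11})^{-1}\omega(z_{12})\bigr)
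\]
predicts the fourth corner with probability at least $1-4\eta$. So, up to an absolute factor in the error, a table with $O(n)$ symbols has a dense group-like subrectangle if and only if it has a dense subrectangle on which the fourth corner is predictable.
\end{remark}

\section{Tables of bounded VC-dimension}\label{sec:nip}

\subsection{Many cuboctahedra give a group}
Let $X\times Y\to Z$ be a table, possibly infinite. For a row $u$ let
\[
R_u=\{(uv_1,uv_2,u'v_1,u'v_2):u'\in X,\ v_1,v_2\in Y\}\subseteq Z^4
\]
be the set of fully defined $2\times2$ arrays with first row $u$. Any three coordinates determine $u',v_1,v_2$, so $R_u$ is Latin.

\begin{definition}\label{def:vc}
The table has \emph{VC-dimension at most $d$} if for every row $u$ the relation
\[
\cR_u=\{(x_1,x_2,y_1,y_2):(x_1y_1,x_1y_2,x_2y_1,x_2y_2)\in R_u\}
\]
has VC-dimension at most $d$.
\end{definition}

A group table has VC-dimension $0$. If a table is definable in an NIP structure, then the relations $\cR_u$ are instances of one formula, so its VC-dimension is finite. The bound is uniform in definable families.

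\begin{theorem}\label{thm:nip}
For all $d\in\mathbb N$ and $\varepsilon,\eta>0$ there is $r$ with the following property. In a table of VC-dimension at most $d$, let $A,B,C$ be sets of at most $n$ rows, columns and symbols. Assume that there are at least $\varepsilon n^5$ cuboctahedra with rows in $A$, columns in $B$ and entries in $C$. Then there are $A'\subseteq A$ and $B'\subseteq B$ of size at least $n/r$ such that:
\begin{enumerate}
\item the table is $(\eta,r)$-group-like on $A'\times B'$;
\item $xy\in C$ for at least $\varepsilon|A'||B'|/5$ pairs $(x,y)\in A'\times B'$.
\end{enumerate}
\end{theorem}
\begin{proof}
We may assume that $\eta\leq1/2$. As before, pass to an ultraproduct of counterexamples, in which $n$ is infinite. A cuboctahedron is determined by $x_1,x_2,y_1,y_2$ and $u=x_1'$. In particular $A$ and $B$ are large. Put
\begin{gather*}
E=\{(x,y)\in A\times B:xy\in C\},\\
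\mathcal E=\{(x_1,x_2,y_1,y_2):(x_i,y_j)\in E\text{ for all }i,j\}.
\end{gather*}
By averaging there is $u\in A$ such that the set $\cR=\cR_u\cap(A^2\times B^2)$ satisfies $\mu(\cR\cap\mathcal E)\geq\varepsilon$. By Fact \ref{fact:vc}, $\cR$ is rectangular. The set $\mathcal E$ need not be rectangular, and we now replace it by one that is.

For $(x_2,y_2)\in A\times B$, let $p_{22}(x_2,y_2)$ be the proportion of the pairs $(x_1,y_1)\in A\times B$ such that
\[
(x_1,x_2,y_1,y_2)\in\cR\quad\text{and}\quad(x_1,y_1),(x_1,y_2),(x_2,y_1)\in E.
\]
Approximating $\cR$ by finite disjoint unions of boxes and applying Lemma \ref{lem:gram} with $t=(x_1,y_1)$, we see that $\st p_{22}$ is rectangular. By Fubini's theorem, $\st p_{22}(x_2,y_2)>0$ at almost every point of $\cR\cap\mathcal E$.

For a standard $\gamma>0$, the entries $x_2y_2$ with $p_{22}(x_2,y_2)\geq\gamma$ take only $O(n)$ values. Indeed, each such entry completes at least $\gamma|A||B|$ distinct triples from $C^3$ to an element of $R_u$, and each triple has at most one completion. Define $p_{ij}(x_i,y_j)$ for the other three corners in the same way. These functions have the same properties.

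Let $q$ be the conditional expectation of $1_E$ on the $\sigma$-algebra generated by the boxes of $A\times B$. Then $\mu(E\cap\{q<\varepsilon/2\})\leq\varepsilon/2$. It follows that the rectangular set
\[
\bigl\{(x_1,x_2,y_1,y_2)\in\cR:q(x_2,y_1)\geq\varepsilon/2\text{ and }\st p_{ij}(x_i,y_j)>0\text{ for all }i,j\bigr\}
\]
has positive measure. Put $\delta=10^{-9}\eta$, and choose a box $A_1\times A_2\times B_1\times B_2$ of positive measure in which this set has density greater than $1-\delta$. By countable additivity, the density remains greater than $1-\delta$ if we require $p_{ij}\geq\gamma$ for a sufficiently small standard $\gamma>0$.

Let $C'$ be the set of all entries $xy$ with $p_{ij}(x,y)\geq\gamma$ for some $i,j$, so that $|C'|=O(n)$. Let $U\subseteq A\times B$ be an internal set which differs from $\{q\geq\varepsilon/2\}$ by a null set. Let $f_{ij}$ be the restriction of the table to those cells of $A_i\times B_j$ whose entry is in $C'$, and restrict $f_{21}$ further to the cells in $U$. Corollary \ref{cor:four} applies with the relation $R_u\cap(C')^4$ and error $\delta$. It gives large $A'\subseteq A_2$ and $B'\subseteq B_1$ on which $f_{21}$ is $(\eta,r)$-group-like, for a standard $r$. This proves (1).

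In particular, $f_{21}$ is defined on at least half of $A'\times B'$, so at least half of this rectangle lies in $U$. Hence
\[
\mu\bigl(E\cap(A'\times B')\bigr)=\int_{A'\times B'}q\,d\mu\geq\frac\varepsilon4\,\mu(A'\times B'),
\]
which proves (2). By \L o\'s's theorem, this contradicts the choice of the counterexamples.
\end{proof}

\subsection{Partially associative operations}

\begin{corollary}\label{cor:assoc}
For all $d\in\mathbb N$ and $\varepsilon>0$ there is $r$ with the following property. Let $\circ\colon X\times X\to X$ be a table of VC-dimension at most $d$, and let $A\subseteq X$ have size $n\geq r$. Assume that
\[
x\circ(b\circ y)=(x\circ b)\circ y,
\]
with all products lying in $A$, for at least $\varepsilon n^3$ triples $(x,b,y)\in A^3$. Then there are $G\in\cN_r$ and an injection $\iota\colon A\to G$ such that $\iota(x\circ y)=\iota(x)\iota(y)$ for at least $n^2/r$ pairs $(x,y)\in A^2$.
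\end{corollary}
\begin{proof}
We first count cuboctahedra, as in \cite{GL}. For $b\in A$, let $\Gamma_b$ be the bipartite graph of pairs $(x,y)$ for which $(x,b,y)$ is one of the given triples. If $\Gamma_b$ has $\varepsilon_bn^2$ edges, then by Cauchy--Schwarz there are at least $\varepsilon_b^4n^4$ quadruples with all four pairs $(x_i,y_j)$ in $\Gamma_b$. Each quadruple gives a cuboctahedron, whose first array has rows $x_i$ and columns $b\circ y_j$, and whose second array has rows $x_i\circ b$ and columns $y_j$. The cuboctahedron determines $b$ and the quadruple. By convexity there are at least $\varepsilon^4n^5$ cuboctahedra.

Apply Theorem \ref{thm:nip} with $\varepsilon^4$ in place of $\varepsilon$ and with $\eta=\varepsilon^4/10$. We obtain $r_0$, a group $G_0\in\cN_{r_0}$ and partial injections $\varphi,\psi,\omega\colon A\to G_0$ such that $\omega(x\circ y)=\varphi(x)\psi(y)$ for at least $\varepsilon^4n^2/(10r_0^2)$ pairs. For all but at most $3n$ of these pairs, the elements $x$, $y$ and $x\circ y$ are distinct.

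A random colouring of $A$ with the colours $1,2,3$ gives three distinct elements the colours $1,2,3$, in this order, with probability $1/27$. Fix a colouring which does so for at least this proportion of our pairs. Let $G=G_0\times\mathbb Z$. Define $\iota(a)$ to be $(\varphi(a),1)$, $(\psi(a),2)$ or $(\omega(a),3)$ according to the colour of $a$, when that value is defined, and extend $\iota$ to an injection on $A$. The conclusion follows for large $r$.
\end{proof}

By Green's theorem \cite{Gr}, the hypothesis on the VC-dimension cannot be removed.

\section{Some further results}\label{sec:further}

\subsection{Definable relations with bounded fibres}
Let $Q\subseteq X\times Y\times Z$ be a relation in which any two coordinates leave at most $k$ choices for the third. A cuboctahedron in $Q$ is a family $(t_v)_{v\in\{0,1\}^3}$ of elements of $Q$ such that $t_v$ and $t_{v'}$ have the same $j$-th coordinate whenever $v$ and $v'$ differ only in position $j$. For the graph of a table this is the earlier notion.

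\begin{corollary}
Let $Q$ as above be definable in an NIP structure with a definable linear order or with definable Skolem functions. For all $\varepsilon,\eta>0$ there is $r$ with the following property. If $|A|,|B|,|C|\leq n$ and $Q\cap(A\times B\times C)$ has at least $\varepsilon n^5$ cuboctahedra, then $Q$ contains the graph of a definable table which satisfies the conclusion of Theorem \ref{thm:nip}, with $\varepsilon k^{-24}$ in place of $\varepsilon$.
\end{corollary}
\begin{proof}
The finite fibres of $Q$ can be enumerated definably. Partition $Q$ according to the positions of a triple in its three fibres. This writes $Q$ as a disjoint union of at most $k^3$ graphs of definable tables. For one of the at most $k^{24}$ ways of assigning a part to each $v\in\{0,1\}^3$, at least $\varepsilon k^{-24}n^5$ cuboctahedra have every $t_v$ in the part assigned to $v$.

Apply Cauchy--Schwarz once in each of the three directions. This bounds the number of such cuboctahedra by the geometric mean of the numbers of cuboctahedra in the eight assigned parts. So one part has at least $\varepsilon k^{-24}n^5$ cuboctahedra in $A\times B\times C$, and Theorem \ref{thm:nip} applies to it.
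\end{proof}

\subsection{Small doubling in cancellative semigroups}

\begin{theorem}\label{thm:semigroup}
For all $K\geq1$ and $\eta>0$ there is $r$ with the following property. If $A$ is a non-empty finite subset of a cancellative semigroup $\Gamma$ and $|AA|\leq K|A|$, then multiplication is $(\eta,r)$-group-like on $A'\times B'$ for some $A',B'\subseteq A$ of size at least $|A|/r$.
\end{theorem}
\begin{proof}
Some $z\in AA$ has at least $|A|/K$ representations as a product of two elements of $A$. So the set $A_0=\{x\in A:z\in Ax\}$ has size at least $|A|/K$, and any two of its elements have a common left multiple.

Given $z_1,z_2,z_3\in AA$, choose $u,v\in\Gamma$ with $uz_1=vz_3$, if possible. Let $\Phi(z_1,z_2,z_3)$ be the unique $z_4\in AA$ with $vz_4=uz_2$, if there is one. Suppose that $(z_1,z_2,z_3)=(x_1y_1,x_1y_2,x_2y_1)$ with $x_i\in A_0$ and $y_j\in A$. Then $u,v$ exist, and any choice of them satisfies $ux_1=vx_2$ by cancellation. Hence $\Phi(z_1,z_2,z_3)=x_2y_2$. Apply Corollary \ref{cor:corner} to the table $A_0\times A\to AA$, with $|A|/K$, $K^2$, $10^{-9}\eta$ in place of $n$, $K$, $\eta$.
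\end{proof}

Our arguments give no information when $K$ grows like a small power of $n$, which is the range of interest for Elekes--Szab\'o problems.

\begin{question}
Fix a sufficiently small $\eta$, and allow $G$ to be an arbitrary group. Does Theorem \ref{thm:config} hold with $|A'|,|B'|\geq(2K)^{-O(1)}n$?
\end{question}

\end{document}
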